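\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\def\M{\overline{\mathcal M}}
\def\O{\mathcal O}
\def\G{\mathcal G}
\def\Z{\mathcal Z}
\def\E{\mathbb E}
\def\Sym{\mathrm{Sym}}
\def\Aut{\mathrm{Aut}}
\def\ord{\mathrm{ord}}

\title{Symmetric differentials on the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We show that, for large genus $g$, every positive-dimensional subvariety of the coarse moduli space of complex curves has big cotangent sheaf, unless it lies in a certain divisor. The divisor is defined over the integers, and has high multiplicity along the boundary and along every locus of curves with automorphisms. In characteristic $p>2g+1$ it yields bigness for the moduli space itself, and forces each rational curve through a general point to carry a multisection of degree $o(g)$.
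\end{abstract}
\maketitle

\section{Introduction.}

Fix a large integer $g$, and let $M_g$ be the coarse moduli space of curves of genus $g$. A variety has \emph{big cotangent sheaf} if, for each normal projective model $Y$ of it and each ample divisor $H$ on $Y$, some $\Sym^a\Omega_Y(-H)$ has a nonzero section on the smooth locus of $Y$. Over $\mathbf C$ this implies general type, by Campana and P\u aun \cite{CP}, and it is a stronger property: smooth hypersurfaces of dimension at least two have no symmetric differentials. We prove it for $M_g$ and, over $\mathbf C$, for all its subvarieties through a general point.

The question of how a general curve can move has driven the study of degenerations of linear series. Severi expected $M_g$ to be unirational. Harris and Mumford \cite{HM} disproved this, and Eisenbud and Harris \cite{EH} used limit linear series to show that $M_g$ is of general type for $g\geq 24$. The bound is now $g\geq19$ (see \cite{NA} and the references there), while $M_{16}$ is uniruled by Farkas and Verra \cite{FV}. Limit linear series were made to work in positive characteristic by Osserman \cite{Oss}, and were recently compactified anew by Esteves, Nigro and Rizzo \cite{ENR}.

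These theorems on $M_g$ concern the canonical class, which leaves two questions aside. The first is about subvarieties through a general point; bounds on the covering genus and on the dimension of uniruled subvarieties are given in \cite{CG}. The second is about positive characteristic, where a variety of general type can be unirational. Sawin \cite{Saw} asked whether Severi's expectation might hold there.

Symmetric differentials bear on both questions. Hodge theory produces them with logarithmic poles on the moduli stack; see Zuo \cite{Zuo} and Viehweg and Zuo \cite{VZ}. Brunebarbe \cite{Bru} removed the poles on covers of high level. Without a level structure there are poles along the boundary, and also along the divisors lying over curves with automorphisms. We cancel all of them with a single modular form, constructed in Proposition~\ref{form}. Finding such forms by counting conditions goes back to Tai \cite{Tai}, for abelian varieties.

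Our Theorem~\ref{first} states that, for $g$ large, each positive-dimensional complex subvariety of $M_g$ on which the form is nonzero has big cotangent sheaf, and that so does $M_g$ in characteristic $p>2g+1$. Our Theorem~\ref{second} is a height inequality for fibrations in positive characteristic. Unlike Szpiro's \cite{Sz}, it has no term counting singular fibers and its constant is linear in $g$. It holds unless the Kodaira--Spencer class is supported on a divisor of degree at most $\epsilon g$.

The form has small slope. Bakker and Grushevsky \cite{BG} have bounded the slope of $\overline M_g$ for large $g$, using the classes $\kappa+t(\psi-\delta_0)$ and their behavior under forgetting points. Proposition~\ref{boundary} uses the same classes, and we claim no novelty for smallness of the slope. What we need, and prove, is that forms of small slope make up a proportion of all forms which stays away from zero. The crux of the paper is Theorem~\ref{sparse}, by which curves with automorphisms impose a proportion of conditions tending to zero. No degeneration of linear series enters the proofs.

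We fall short of answering Sawin's question. Theorem~\ref{second} reduces it, for $p>2g+1$, to rational curves tangent to a small secant variety of the bicanonical curve, and we are unable to exclude those. We also do not treat wild automorphisms, and make no attempt to compute how large $g$ must be.

\section{Volumes}

In this section we work over $\mathbf C$. \textbf{Fix} the usual classes $\lambda$, $\psi_i$, $\delta_i$ and $\delta$ on the stacks $\M_{g,n}$. Let $\kappa$ be the class of Arbarello and Cornalba. It is ample, and pulls back to the sum of the classes $\kappa$ under gluing maps. On $\M_g$ we have $\kappa=12\lambda-\delta$. The $\psi_i$ are nef. See \cite{ACG} for these facts.

\subsection{Weil--Petersson volumes}

Put $V_{g,n}:=\int_{\M_{g,n}}e^\kappa$ and $V_g:=V_{g,0}$. Up to the factor $(2\pi^2)^{3g-3+n}$, this is the Weil--Petersson volume. \textbf{Fix} $\beta:=2/\pi^2$. By Mirzakhani and Zograf \cite{MZ}, for each $n$ there is $c_n>0$ such that
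\begin{equation}\label{V1}
V_{g,n}\sim c_n\,\beta^g\,(2g-3+n)!/\sqrt g\qquad\text{as }g\to\infty.
\end{equation}
By Mirzakhani \cite[\S 3]{Mir}, there is a constant $c$ such that, for all $g,n$ and all $y_i\geq0$,
\begin{equation}\label{V2}
V_{g,n+1}\leq c\,(2g-2+n)V_{g,n}\quad\text{and}\quad
\int_{\M_{g,n}}e^{\kappa+\sum y_i\psi_i}\leq e^{\pi\sum\sqrt{y_i}}\,V_{g,n}.
\end{equation}
Combining \eqref{V1} with the first inequality, and enlarging $c$, we get
\begin{equation}\label{V3}
V_{g,n}\leq c^{n+1}\beta^g\,\chi!\,\chi^{-3/2},\qquad\text{where }\chi:=2g-2+n.
\end{equation}

\subsection{Counting sections}

Let $\mathcal Y$ be a connected smooth proper Deligne--Mumford stack of dimension $N$, with projective coarse space $Y$ and generic stabilizer $\Gamma$. For a $\mathbf Q$-divisor class $D$, put $v(D):=\lim h^0(\ell D)/\ell^N$, the limit taken over divisible $\ell$. If $D$ is nef then $v(D)=|\Gamma|\int_{\mathcal Y}e^D$.

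For a torsion-free sheaf $\G$ on $\mathcal Y$, let $r(\G)$ be the dimension of the $\Gamma$-invariant part of its generic fiber.

\begin{defn}
We say $\G$ is \emph{bounded by $D$} if $\mu_{\max}(\G|_B/\text{torsion})\leq D\cdot B$ for each map $B\to\mathcal Y$ from a smooth projective curve whose image meets a certain dense open substack.
\end{defn}

As $B$ may be replaced by a finite cover, it is enough to test invertible subsheaves. Bounds add up under tensor products and symmetric powers.

\begin{prop}\label{count}
Given $D$, $a$ and $\epsilon>0$, the following holds for $\ell\gg0$. If $\G$ has rank at most $\ell^a$ and is bounded by $\ell D$, then $h^0(\G)\leq r(\G)\,\ell^N(v(D)+\epsilon)$.
\end{prop}

\begin{proof}
Adding an ample class to $D$, and using the continuity of $v$, we may assume $D$ is big. By Fujita approximation and the orthogonality theorem \cite[Thm.~4.1]{BDPP}, there are a resolution $Y'\to Y$ and a very ample $H$ on $Y'$ such that
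\[
(D\cdot H^{N-1})^N/(H^N)^{N-1}\leq N!\,(v(D)+\epsilon/2).
\]
Push $\G$ down to $Y$, pull it back to $Y'$ and divide by torsion. The resulting sheaf $G$ has rank $r:=r(\G)$, and $h^0(\G)\leq h^0(G)$. A general complete intersection curve in $Y'$ lifts to $\mathcal Y$ after a finite cover, on which $G$ embeds in $\G$ modulo torsion. Hence $\mu_{\max}(G)\leq\ell D\cdot H^{N-1}$. Langer's bound \cite[Thm.~3.3]{La2} gives
\[
h^0(G)\leq \frac{rH^N}{N!}\Big(\frac{\max(\mu_{\max}(G),0)}{H^N}+\log(r+1)+N\Big)^N,
\]
and the statement follows because $\log(r+1)=o(\ell)$.
\end{proof}

\subsection{Vanishing along the boundary}

\begin{prop}\label{boundary}
For each $A>0$ we have $\liminf_{g\to\infty}v(\kappa-A\delta)/V_g>0$, where the volume is taken on $\M_g$.
\end{prop}

\begin{proof}
Put $u_g(t):=v(\kappa-t\delta_0)/V_g$ for $t\geq0$. It is nonincreasing, with $u_g(0)=1$. Put $n:=3g-3$. When $\kappa-t\delta_0$ is big, the Khovanskii--Teissier inequality gives $u_g(t)\leq(1-t\,\delta_0\kappa^{n-1}/\kappa^n)^n$. Thus, by \eqref{V1}, there is $c'>0$ independent of $g$ such that
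\begin{equation}\label{decay}
u_g(t)\leq\exp\big(-tV_{g-1,2}/2V_g\big)\leq e^{-c't}.
\end{equation}

Next we compare consecutive genera. Let $\xi\colon\M_{g-1,2}\to\M_g$ be the gluing map and $\rho\colon\M_{g-1,2}\to\M_{g-1}$ the forgetful map. Let $\Delta$ be the divisor where the two points collide. The classes $\omega_i:=\psi_i-\Delta$ are nef, being pullbacks of $\psi$ from $\M_{g-1,1}$. We have
\[
\xi^*(\ell\kappa-j\delta_0)=\rho^*(\ell\kappa-j\delta_0)+(\ell+j)(\psi_1+\psi_2)-(\text{effective}).
\]
Let $0\leq t<t'\leq T$ be rational, and $\ell t\leq j<\ell t'$. Put $\G_j:=\rho_*\xi^*\O(\ell\kappa-j\delta_0)$ and $\chi:=2g-4$. On a general fiber of $\rho$ we have $(\psi_1+\psi_2)^2=2\chi^2+4\chi\leq 8g^2$. So $\G_j$ has rank at most $5g^2(1+T)^2\ell^2$ for $\ell\gg0$.

An invertible subsheaf of $\G_j$ over a curve $B$ yields an effective divisor on the threefold over $B$. Intersect it with $\omega_1\omega_2$, which has degree $\chi^2$ on a fiber and satisfies
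\[
\rho_*\big((\psi_1+\psi_2)\omega_1\omega_2\big)=(2\chi+2)\kappa.
\]
It follows, for $g\geq6$, that $\G_j$ is bounded by $\ell((1+\eta)\kappa-t\delta_0)$, where $\eta:=2(1+T)/g$.

Now, $h^0(\ell\kappa-\ell t\delta_0)-h^0(\ell\kappa-\ell t'\delta_0)\leq\sum_jh^0(\G_j)$. Apply Proposition~\ref{count}. Since $(1+\eta)^{3g}\leq e^{6(1+T)}$, and $g^2V_{g-1}/V_g$ is bounded by \eqref{V1}, there is $K$ depending only on $T$ such that
\begin{equation}\label{step}
u_g(t)-u_g(t')\leq K(t'-t)\,u_{g-1}\big(t/(1+\eta)\big).
\end{equation}
In particular, the $u_g$ are equicontinuous on compact sets.

By contradiction, suppose $u_{g_i}(A)\to0$ for a sequence $g_i\to\infty$. Passing to a subsequence, we may assume that $u_{g_i+j}$ converges locally uniformly to a function $w_j$, for each $j\geq0$. By \eqref{step}, the $w_j$ are locally Lipschitz and $-w_j'\leq Kw_{j-1}$ on $[0,T]$.

The function $w_0$ vanishes on $[A,\infty)$. If $w_{j-1}$ does, then $w_j$ is constant there, hence zero by \eqref{decay}. So all the $w_j$ vanish at $A$. Taking $T=A$ we get $w_j(t)\leq K\int_t^Aw_{j-1}$, whence $w_j(0)\leq (KA)^j/j!$. This is absurd for large $j$, as $w_j(0)=1$. Thus $\liminf u_g(A)>0$.

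It remains to impose vanishing along the $\delta_i$ for $i>0$. Restricting to $\M_{i,1}\times\M_{g-i,1}$, and using \eqref{V1} and \eqref{V2}, we see that this lowers the volume by at most
\[
2Ae^{2\pi\sqrt A}\sum_{1\leq i\leq g/2}V_{i,1}V_{g-i,1}
=O\Big(\frac{\beta^g}{\sqrt g}\sum_i(2i-2)!\,(2g-2i-2)!\Big)=O(V_g/g).\qedhere
\]
\end{proof}

\section{Curves with automorphisms}

\subsection{Weighted orders}

Let $k$ be an algebraically closed field. A \emph{tame pair} $(X,\sigma)$ is a stable curve $X$ of genus $g$ over $k$ with an embedding $\sigma\colon\boldsymbol\mu_m\to\Aut(X)$, where $m>1$ is invertible in $k$. A component of $X$ is \emph{fixed} if $\boldsymbol\mu_m$ fixes each of its points, and \emph{moved} otherwise. Let $h(\sigma)$ be the degree of $\omega_X$ on the union of the moved components. It is locally constant in families of tame pairs.

Choose coordinates $x_1,\dots,x_{3g-3}$ on the deformation space of $X$ such that $\zeta\in\boldsymbol\mu_m$ multiplies $x_j$ by $\zeta^{ma_j}$, where $0\leq a_j<1$. Give $x_j$ the weight $a_j$.

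\begin{defn}
The \emph{weighted order} $\ord_\sigma F$ of a section $F$ of an invertible sheaf on $\M_g$ is the least weight of a monomial in its expansion at $X$.
\end{defn}

It does not depend on the coordinates, because each monomial with the same character as $x_j$ has weight at least $a_j$.

\begin{thm}\label{sparse}
Let $k=\mathbf C$ and $A>0$. There are numbers $\eta_g\to0$ such that, for $\ell\gg0$, the sections $F$ of $\ell\kappa$ satisfying $\ord_\sigma F\geq A\ell h(\sigma)$ for all tame pairs form a subspace of codimension at most $\eta_gV_g\,\ell^{3g-3}$.
\end{thm}

We defer the proof to Section~\ref{sparseness}, and first draw the consequences.

\subsection{The form}

\begin{prop}\label{form}
For each integer $A>0$ there is $g_0$ with the following property. For $g\geq g_0$ there are $\ell>0$ and a section $F$ of $\ell\kappa$ on $\M_g$ over $\mathbf Z$ such that, over each algebraically closed field,
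\begin{enumerate}
\item $F$ is nonzero and vanishes to order at least $A\ell$ along the boundary;
\item $\ord_\sigma F\geq A\ell h(\sigma)$ for each tame pair $(X,\sigma)$.
\end{enumerate}
\end{prop}

\begin{proof}
Over $\mathbf C$, such an $F$ exists by Proposition~\ref{boundary} and Theorem~\ref{sparse}. The conditions are linear and stable under $\Aut(\mathbf C)$. So we may take for $F$ a primitive integral section of $\ell\kappa-A\ell\delta$. Then (1) holds over each field.

Let $(X,\sigma)$ be a tame pair in characteristic $p$. The action on the deformation space over the Witt vectors can be diagonalized. Its fixed locus is formally smooth, and its points in characteristic zero are tame pairs with the same weights and the same $h$. Expand $F$ in the coordinates of nonzero weight. The coefficient of a monomial of weight less than $A\ell h(\sigma)$ is a function on the fixed locus which vanishes in characteristic zero. Hence it is zero.
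\end{proof}

Let $R$ be a discrete valuation ring over $k$, with parameter $t$. Consider a smooth curve of genus $g$ over its fraction field which acquires stable reduction after a tame extension. This is automatic in characteristic $0$ and in characteristic $p>2g+1$. After completing and enlarging the residue field, the minimal such extension is given by $s^m=t$, and $\boldsymbol\mu_m$ acts faithfully on the stable limit $X$.

Normalize valuations so that $t$ has valuation $1$. Let $\delta_R$ be the sum of the valuations of the smoothing parameters of the nodes of $X$. Put $h_R:=h(\sigma)$ for the above action $\sigma$, and $h_R:=0$ if $m=1$.

\begin{prop}\label{arcs}
With this notation:
\begin{enumerate}
\item The valuation of $F$ is at least $A\ell(\delta_R+h_R)/2$.
\item The invariants have codimension at most $2h_R$ in $H^0(X,\omega_X)$.
\item The curve $X$ has at most $\delta_R+3h_R$ nodes.
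\end{enumerate}
\end{prop}

\begin{proof}
The map to the deformation space is equivariant, so $x_j$ pulls back to $s^{ma_j}$ times a power series in $t$. Hence the valuation of $F$ is at least $\ord_\sigma F\geq A\ell h_R$. It is also at least $A\ell\delta_R$, which proves (1).

If $\omega_X$ has degree $x$ on a component, it has at most $2x$ independent sections there, and the component contains at most $3x$ nodes. An eigenform with nontrivial character vanishes on the fixed components, whence (2). A node with both branches on fixed components has an invariant smoothing parameter, whose valuation is thus a positive integer. This gives (3).
\end{proof}

\section{Bigness}

\subsection{Poles of the Higgs field}

Let $Y$ be a normal projective variety with a rational map to $M_g$ whose general value is a curve without automorphisms. \textbf{Assume} the characteristic is $0$ or greater than $2g+1$. Over an open subset of $Y$ we have the Hodge bundle $\E$ and the Higgs field
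\[
\theta\colon\E\longrightarrow\E^*\otimes\Omega_Y.
\]
For each prime divisor $P$ of $Y$, the local ring at $P$ defines numbers $\delta_P$ and $h_P$. Near a general point of $P$, the stable model extends $\E$ over the cover $s^m=t$.

\begin{prop}\label{poles}
Write $\theta$ as a matrix with entries in the pullback of $\Omega_Y$, using a basis of the extension of $\E$. Then all its minors have valuation at least $-10(\delta_P+h_P)$ along $P$.
\end{prop}

\begin{proof}
The field $\theta$ has logarithmic poles on the cover. Since $ds/s=dt/mt$, all entries have valuation at least $-1$, and only the coefficient of $dt$ can have a pole. The residue of $\theta$ along $s=0$ is the monodromy pairing, which factors through the residues of forms at the nodes.

By Proposition~\ref{arcs}, along $s=0$ the invariant forms without residues make up a subbundle of corank $\nu\leq\delta_P+5h_P$. Extend a basis of it to invariant sections of $\E$, and complete these to a basis. In an entry pairing two of the first $g-\nu$ sections, the coefficient of $dt/t$ is an invariant function vanishing for $s=0$. It is thus divisible by $t$. So all the poles lie in $\nu$ rows and $\nu$ columns, and each minor has valuation at least $-2\nu$.
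\end{proof}

\subsection{First main theorem}

\begin{thm}\label{first}
There is $g_0$ such that the following hold for each $g\geq g_0$.
\begin{enumerate}
\item Over $\mathbf C$, there is a proper closed subset $Z\subset M_g$ such that every positive-dimensional subvariety of $M_g$ not contained in $Z$ has big cotangent sheaf.
\item Over each algebraically closed field of characteristic $p>2g+1$, the variety $M_g$ has big cotangent sheaf.
\end{enumerate}
\end{thm}

\begin{proof}
Take $F$ as in Proposition~\ref{form} for $A=480$, and let $Z$ be its zero locus. Over $\mathbf C$ it contains all curves with automorphisms. Let $Y$ be a normal projective model of the variety under consideration. We may replace $Y$ by a higher model. So assume it maps to $\overline M_g$, and is smooth in case (1).

By Proposition~\ref{arcs}, the class $\kappa-240\sum_P(\delta_P+h_P)P$ is $\mathbf Q$-effective on $Y$. Since $12\lambda=\kappa+\delta$, the class
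\[
L:=\lambda-10\sum_P(\delta_P+h_P)P
\]
is the sum of $\kappa/24$ and an effective class. Thus $L$ is big.

Consider case (2). A sum of Schiffer variations at $g$ general points induces an isomorphism $H^0(X,\omega_X)\to H^1(X,\O_X)$, so $\det\theta\neq0$. By Proposition~\ref{poles}, for divisible $a$ the power $(\det\theta)^a$ is a section of $\Sym^{ag}\Omega_Y(-a(\lambda+L))$ on the smooth locus of $Y$. As $\lambda+L$ is big, (2) follows.

For (1) we use the method of Viehweg and Zuo \cite{VZ}. We may assume the family is smooth away from a normal crossings divisor. Let $\tau\colon Y'\to Y$ be a Kawamata covering on which the monodromy is unipotent and $L$ is integral. The $g$-th exterior power of the variation of Hodge structure has the logarithmic Higgs bundle
\[
\bigoplus_j\mathcal E_j,\qquad\text{where }\mathcal E_j:=\textstyle\bigwedge^{g-j}\E\otimes\bigwedge^j\E^*.
\]
The $j$-th iterate of its Higgs field on $\mathcal E_0=\det\E$ is given by the $j\times j$ minors of $\theta$. Let $r$ be the largest $j$ for which this iterate is nonzero. Then the $r$-th iterate has coefficients in the kernel $\mathcal N$ of the Higgs field on $\mathcal E_r$. By Proposition~\ref{poles} it gives, in codimension one, a nonzero map
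\[
\mathcal N^*\otimes\tau^*L\longrightarrow\tau^*\Sym^r\Omega_Y.
\]

The dual of the kernel of such a Higgs field is weakly positive \cite{Zuo,PW}. Let $H$ be ample on $Y$. Since $L$ is big, for some $a$ the reflexive hull of $\Sym^a(\mathcal N^*\otimes\tau^*L)(-\tau^*H)$ is generically generated by global sections. So $\tau^*(\Sym^{ar}\Omega_Y(-H))$ has a nonzero section. Its norm is a nonzero section of $\Sym^{ard}\Omega_Y(-dH)$, where $d=\deg\tau$. As $H$ is arbitrary, (1) follows.
\end{proof}

\section{Sparseness}\label{sparseness}

This section is devoted to Theorem~\ref{sparse}. The letter $C$ stands for constants depending only on $A$, not always the same.

\begin{proof}[Proof of Theorem~\ref{sparse}]
The tame pairs form a smooth proper stack, finite and unramified over $\M_g$. Let $\Z$ be a connected component of it, $(X,\sigma)$ a general point of $\Z$, and $h:=h(\sigma)$. Let $N^*=\bigoplus_{0<a<1}N^*_a$ be the conormal bundle of $\Z$, decomposed by weights. Filtering by powers of the ideal of $\Z$, we see that the points of $\Z$ impose at most $h^0(\Z,\G)$ conditions, where
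\[
\G:=\O(\ell\kappa)\otimes\bigoplus_{\sum ak_a<A\ell h}\ \bigotimes_a\Sym^{k_a}N^*_a.
\]

We attach a graph $\Lambda$ to $\Z$. Its vertices $v$ are the orbits of components of $X$, and are labeled as fixed or moved. Let $h_v$ be the degree of $\omega_X$ on the orbit $v$, and $d_v$ the order of the image of $\boldsymbol\mu_m$ in its automorphism group. The quotient of the normalization of the orbit is a connected smooth curve; let $\gamma_v$ be its genus. Mark on it the branch points and the images of the nodes, $n_v$ points in all.

An orbit of nodes gives two marked points, unless an element of $\boldsymbol\mu_m$ exchanges the two branches of a node in it. If it gives two, we join them by an edge. The remaining marked points are unlabeled legs. Write $n_v=e_v+b_v$, where $e_v$ counts half-edges and $b_v$ legs. Let $q$ be the number of vertices and $E$ that of edges. Put $s_v:=2\gamma_v+n_v$.

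\vskip0.2cm
{\bf First Claim:} {\it We have $d_vs_v\leq170h_v$ for each $v$. Each node of $X$ lies on a moved component, and fixed vertices have no legs. In particular, $q$, $E$ and $\sum n_v$ are at most $Ch$.}

\begin{proof}[Proof of first claim]
By the Hurwitz formula, $h_v/d_v$ is minus the Euler characteristic of a hyperbolic orbifold of genus $\gamma_v$ with $n_v$ cone points and cusps. So it is at least $1/42$, and at least $s_v/2-2$. This gives the inequality. A node with both branches on fixed components can be smoothed equivariantly, so does not occur at a general point of $\Z$. The rest follows, as $h$ is the sum of the $h_v$ over the moved $v$.
\end{proof}

Call \emph{parts} the moved vertices and the orbits of nodes. The conormal lines to the boundary at the nodes of $X$ span a subbundle of $\Omega_{\M_g}|_\Z$. The quotient is the sum of the cotangent spaces to the moduli of the pointed normalized components, and each of these consists of sections of $\omega_X^{\otimes2}$ on the component. Taking noninvariant summands, we get a two-step filtration of $N^*$. Its graded bundle is, \'etale locally, a direct sum indexed by the parts.

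\vskip0.2cm
{\bf Second Claim:} {\it The weights in the summand of a moved vertex $v$ are at least $1/d_v$. Those in the summand of an orbit of nodes joining $v$ and $v'$ are at least $1/d_vd_{v'}$. The product of the inverses of all the weights of $N^*$ is at most $C^h$.}

\begin{proof}[Proof of second claim]
The weights for $v$ are multiples of $1/d_v$. Each has multiplicity at most $2s_v$, since an eigenspace consists of sections of an invertible sheaf of degree at most $2(s_v-2)$ on the quotient curve. As $\prod_{0<i<d}d/i\leq e^d$, the vertex contributes at most $e^{2d_vs_v}$ to the product.

The weights for an orbit of $l$ nodes joining $v$ and $v'$ are multiples of $1/d_vd_{v'}$. They are distinct and congruent modulo $1/l$, and $l\leq d_vd_{v'}$. In fact $l\leq\min(d_v,d_{v'})$, because an element acting trivially on either orbit fixes the nodes. So the orbit contributes at most $d_vd_{v'}e^l\leq e^{2(d_v+d_{v'})}$. The sum of the $d_v+d_{v'}$ over all orbits of nodes is at most $Ch$, by First Claim.
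\end{proof}

Taking quotients defines a dominant, generically finite rational map
\[
\Z\dashrightarrow\Big[\prod_v\M_{\gamma_v,n_v}\big/\Aut\Lambda\Big],
\]
where $\Aut\Lambda$ acts on half-edges and legs as well as vertices. Let $\deg\Z$ be its degree as a map of stacks. Put $V_\Lambda:=\prod_vV_{\gamma_v,n_v}/|\Aut\Lambda|$.

\vskip0.2cm
{\bf Third Claim:} {\it For $\ell\gg0$ we have $h^0(\Z,\G)\leq C^h(\deg\Z)V_\Lambda\,\ell^{3g-3}$.}

\begin{proof}[Proof of third claim]
Let $P\leq Ch$ be the number of parts. Let $\Z'\to\Z$ be the finite \'etale cover parameterizing the ways of giving each part $i$ a positive integer $\mu_i$, with $\sum\mu_i\leq Ah+P$. Its degree is at most $C^h$. On $\Z'$, let $\G'$ be the summand of the graded bundle of $\G$ spanned by the monomials with weight at most $\ell\mu_i$ in each part $i$. Every monomial satisfies this for some choice of the $\mu_i$. Hence $h^0(\Z,\G)\leq h^0(\Z',\G')$.

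Write $\kappa=\sum_v\kappa^v$ on $\Z'$, where $\kappa^v$ is the sum of the classes $\kappa$ of the components in the orbit $v$. Take a family of such components over a curve, and an invertible subsheaf $M$ of the direct image of $\omega^{\otimes2}$. Then $2\omega-M$ is effective. Intersecting with the nef class $\omega$ gives $\deg M\leq2\kappa^v/h_v$. So, by Second Claim, $\G'$ is bounded by $\ell D$ for the nef class
\[
D:=\sum_v\Big(1+\frac{2d_v\mu_v}{h_v}\Big)\kappa^v+\sum_o\mu_od_vd_{v'}(\psi_o+\psi_o').
\]
Here $\mu_v:=0$ for $v$ fixed, $o$ runs over the orbits of nodes, $v,v'$ are the ends of $o$, and $\psi_o,\psi_o'$ are the cotangent classes at the branches of a node in $o$.

Let $c\leq Ch$ be the rank of $N^*$ and $a_1,\dots,a_c$ its weights. The generic stabilizer $\Gamma$ of a component of $\Z'$ acts faithfully on the deformation space of $X$ and trivially on the tangent space to $\Z'$. So it acts faithfully on $N^*$. The proportion of invariants in $\G$ thus tends to $1/|\Gamma|$ as $\ell\to\infty$. By Second Claim,
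\[
r(\G')\leq(1+o(1))\frac{(A\ell h)^c}{|\Gamma|\,c!\prod a_j}\leq\frac{C^h\ell^c}{|\Gamma|}.
\]
Proposition~\ref{count} now gives $h^0(\Z',\G')\leq C^h\ell^{3g-3}\int_{\Z'}e^D$.

We compute the integral on a generically finite cover, over which the components are admissible covers of stable pointed curves. Let $\kappa_v$ be the class $\kappa$ of $\M_{\gamma_v,n_v}$. Then $d_v\kappa_v-\kappa^v$ is a nonnegative combination of $\psi$ classes. Also, each cotangent class upstairs is the one downstairs divided by the ramification index. So $D$ is dominated, with nef difference, by
\[
\sum_vc_v\Big(\kappa_v+\sum_iy_{v,i}\psi_i\Big),\qquad\text{where }c_v:=d_v\Big(1+\frac{2d_v\mu_v}{h_v}\Big).
\]
Here $y_{v,i}:=2\mu_od_{v'}$ if the $i$-th point comes from an orbit $o$ with ends $v,v'$, and $y_{v,i}:=0$ otherwise.

We have $c_v=1$ for fixed $v$. Since $\dim\M_{\gamma_v,n_v}\leq3s_v/2$, First Claim gives $\prod c_v^{\dim\M_{\gamma_v,n_v}}\leq C^h$. Furthermore, $\sqrt{2\mu_od_{v'}}\leq\mu_o+d_{v'}$, so $\sum\sqrt{y_{v,i}}\leq Ch$. The claim follows from \eqref{V2}.
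\end{proof}

{\bf Fourth Claim:} {\it The sum of $\deg\Z$ over all the components $\Z$ with given $h$ and $\Lambda$ is at most $C^h$.}

\begin{proof}[Proof of fourth claim]
It is enough to count the isomorphism classes of pairs $(X,\sigma)$ with given labeled quotient curves. There are at most $C^h$ choices for the $d_v$, by First Claim, and $m$ is their least common multiple. There are at most $d_v^{s_v}$ torsors under $\boldsymbol\mu_{d_v}$ over the punctured curve at $v$. An edge joining $v$ and $v'$ can be glued equivariantly in at most $\min(d_v,d_{v'})$ ways. The fiber over a leg at $v$ is either left alone, or glued to itself in at most $d_v$ ways. The product of all these numbers is at most $C^h$, again by First Claim.
\end{proof}

{\bf Fifth Claim:} {\it The sum of the $V_\Lambda$ over the graphs occurring for a given $h$ is at most $(C\sqrt h/g)^h\,V_g$.}

\begin{proof}[Proof of fifth claim]
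Label the vertices, half-edges and legs, and forget how the half-edges are paired. This bounds the sum by
\begin{equation}\label{wick}
\sum\frac{(2E-1)!!}{q!}\prod_{v=1}^q\frac{V_{\gamma_v,n_v}}{e_v!\,b_v!},
\end{equation}
taken over the sequences of triples $(\gamma_v,e_v,b_v)$, labeled as fixed or moved, which occur. The first factor is at most $C^hh^{E-q}$, because $E\leq Ch$ and $h^q/q!\leq e^h$.

Put $\chi_v:=s_v-2\geq1$. The sum of the $\chi_v$ over the fixed vertices is $2g-2-h$. So $\sum\gamma_v\geq g-Ch$ and $\prod\chi_v\geq g/C^h$. By \eqref{V3},
\[
\prod_vV_{\gamma_v,n_v}\leq C^h\beta^gg^{-3/2}\prod_v\chi_v!.
\]
Put $x_v:=\max(2\gamma_v-2,0)$ and $y:=(2g-2)/h\geq1$. By the multinomial theorem,
\[
\frac{\chi_v!}{e_v!\,b_v!}\leq
\begin{cases}
3^{s_v}\,x_v! & \text{if $v$ is moved,}\\
(1+1/y)^{\chi_v}\,y^{\chi_v-x_v}\,x_v! & \text{if $v$ is fixed.}
\end{cases}
\]
The product of the $(1+1/y)^{\chi_v}$ over the fixed vertices is at most $e^h$. Put
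\[
x:=\sum_{v\text{ moved}}x_v,\qquad j:=\sum_{v\text{ fixed}}(\chi_v-x_v),\qquad z:=\sum_{v\text{ fixed}}x_v=2g-2-h-j.
\]
Then $x$ and $j$ are at most $Ch$.

There are at most $C^h$ choices for all the data in \eqref{wick} other than the positive genera of the fixed vertices, and they determine $x$, $j$ and $z$. Since $\sum_ii!\,(z-i)!\leq3\,z!$, the sum of $\prod_{v\text{ fixed}}x_v!$ over those genera is at most $3^qz!$. Moreover,
\[
z!\leq(2g-2)!\,\Big(\frac e{2g-2}\Big)^{h+j}\quad\text{and}\quad\prod_{v\text{ moved}}x_v!\leq C^hh^x.
\]
As $\beta^gg^{-3/2}(2g-2)!\leq CV_g$ by \eqref{V1}, each of the $C^h$ choices contributes at most
\[
C^h\,h^{E-q+x-j}\,g^{-h}\,V_g.
\]

It remains to show that $E-q+x-j\leq h/2$. Let $E'$ be the number of edges with a fixed end, $q_0$ the number of fixed vertices of genus $0$, and $q_1$ the number of moved vertices. Then $j=E'-2q_0$ and $q\geq q_0+q_1$. Also $q_0\leq E'/3$, by stability. Hence
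\[
E-q+x-j\leq E-\frac{E'}2-q_1+x=\sum_{v\text{ moved}}\Big(\frac{e_v}2+x_v-1\Big).
\]
Each summand is at most $\max(0,2\gamma_v-2+e_v)\leq h_v/d_v\leq h_v/2$.
\end{proof}

Since $h\leq2g-2$, the last three claims bound the total number of conditions, for $\ell\gg0$, by
\[
V_g\,\ell^{3g-3}\sum_{h=1}^{2g-2}\big(C/\sqrt g\big)^h.
\]
The sum tends to zero as $g\to\infty$, which finishes the proof of Theorem~\ref{sparse}.
\end{proof}

\section{Fibrations in positive characteristic}

\textbf{Fix} an algebraically closed field $k$ of characteristic $p>0$.

\subsection{Review}

A \emph{fibration} is a relatively minimal map $f\colon S\to B$ from a smooth projective surface to a smooth projective curve, whose generic fiber $X$ is smooth, geometrically connected and of genus $g$. Put
\[
\omega:=\omega_{S/B},\qquad b:=\deg K_B,\qquad e_f:=c_2(S)-(2g-2)b.
\]
Noether's formula reads $\omega^2+e_f=12\chi_f$, where $\chi_f:=\deg\det Rf_*\O_S$.

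We call $f$ \emph{tame} if $X$ acquires stable reduction after a tame extension at each point of $B$. This holds if $f$ is semistable, and always holds if $p>2g+1$. We write $\lambda$, $\kappa$ and $\delta$ for the degrees of these classes under the moduli map $B\to\overline M_g$.

After a base change, the pullback of $\omega$ to a common model is the sum of the dualizing sheaf of the stable model, which is nef \cite{Sz}, and an effective vertical divisor. Since $\omega$ is nef on the fibers, it follows that $\omega$ is nef and $\omega^2\geq\kappa$. If $f$ is not isotrivial then $\kappa>0$.

\begin{prop}\label{slope}
Let $A$ and $F$ be as in Proposition~\ref{form}. If $f$ is tame and $F$ does not vanish at $X$, then $e_f\leq48\,\omega^2/A$.
\end{prop}

\begin{proof}
Near a point $P\in B$, the surface $S$ is birational to the quotient of the stable model by $\boldsymbol\mu_m$, which has rational singularities. So $R^1f_*\O_S$ is the invariant part of the dual Hodge bundle. A trivial eigenvalue contributes nothing to $\chi_f-\lambda$, and a nontrivial one contributes less than $1$. By Proposition~\ref{arcs}, we get $\chi_f\leq\lambda+2\sum h_P$ and $\delta+\sum h_P\leq2\kappa/A$. Hence
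\[
e_f=12\chi_f-\omega^2\leq\delta+24\sum h_P\leq48\kappa/A\leq48\,\omega^2/A.\qedhere
\]
\end{proof}

The Kodaira--Spencer class $\xi_f\in H^1(X,T_X)$ is the class of the extension $\Omega_S|_X$ of $\omega_X$ by $\O_X$. We say it is \emph{supported} on an effective divisor $D$ of $X$ if it maps to zero in $H^1(X,T_X(D))$. Equivalently, it lies in the span of $D$ in bicanonical space.

\subsection{Second main theorem}

The proof below follows the argument by instability of Bogomolov and Miyaoka, with the Frobenius descent used by Shepherd-Barron \cite{SB}.

\begin{thm}\label{second}
For each $\epsilon\in(0,1]$ there is $g_0$, independent of $k$, with the following property. For $g\geq g_0$ there is a proper closed subset $Z\subset M_g$ such that each tame fibration $f$ with $\xi_f\neq0$ and generic fiber not in $Z$ satisfies one of the following:
\begin{enumerate}
\item $\omega_{S/B}^2\leq8\epsilon^{-2}g\deg K_B$;
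\item $\xi_f$ is supported on a nonzero divisor of degree at most $\epsilon g$, defined over $k(B)$.
\end{enumerate}
In particular, if $p>2g+1$, then {\rm(2)} holds for the fibration over the normalization of each rational or elliptic curve in $M_g$ not contained in $Z$.
\end{thm}

\begin{proof}
Take $A\geq768/\epsilon^2$. Let $Z$ be the union of the zero locus of $F$ and the locus of curves with automorphisms. Then $e_f\leq\epsilon^2\omega^2/16$ by Proposition~\ref{slope}. Put
\[
\Delta:=c_1(S)^2-4c_2(S)=\omega^2-4e_f-4(g-1)b.
\]
If $\Delta\leq\omega^2/4$ then $\omega^2\leq8(g-1)b$, and (1) holds. So assume $\Delta>\omega^2/4$.

Fix an ample divisor $H$ on $S$. A strongly semistable bundle of rank two has $c_1^2\leq4c_2$ \cite[Thm.~3.2]{La1}. So there is a least $n\geq0$ such that the $n$-th Frobenius pullback of $\Omega_S$ is unstable. Let $L$ be its saturated destabilizing subsheaf, and put $G:=2L-p^nK_S$. Then $G\cdot H>0$, and computing $c_2$ gives $G^2\geq p^{2n}\Delta>0$. By the index theorem, $G\cdot\omega>0$ and $G\cdot\Phi>0$, where $\Phi$ is a fiber of $f$.

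Suppose $n>0$. By the minimality of $n$ and Cartier descent, $L$ is not preserved by the canonical connection. Its second fundamental form is a nonzero map $\O_S(G)\to\Omega_S$. Since $G\cdot\Phi>0$, the composition with $\Omega_S\to\omega$ is nonzero. Thus $G\cdot\omega\leq\omega^2$, and the index theorem gives $G^2\leq\omega^2$. But then $\Delta\leq\omega^2/p^2$, a contradiction.

So $L\subset\Omega_S$ and $L\cdot\Phi>g-1$. Hence $L=\omega(-D)$ for an effective divisor $D$ with $d:=D\cdot\Phi<g-1$. The class $\xi_f$ is supported on $D|_X$, which is nonzero because $\xi_f\neq0$. If $d\leq\epsilon g$ we have (2).

Assume $d>\epsilon g$. The inequality $c_2(S)\geq L\cdot(K_S-L)$ reads $e_f+db\geq\omega\cdot D-D^2$. Since $(2g-2)D-d\omega$ is orthogonal to $\Phi$, its square is at most zero, that is,
\[
D^2\leq\frac d{g-1}\,\omega\cdot D-\frac{d^2}{(2g-2)^2}\,\omega^2.
\]
As $\omega\cdot D\geq0$, we get $e_f+db\geq\epsilon^2\omega^2/4$. So $db\geq\epsilon^2\omega^2/8$, which gives (1).

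Finally, let $B$ be the smooth projective model of a rational or elliptic curve in $M_g$ not contained in $Z$. Its generic point is a curve without automorphisms, so there is a fibration over $B$ inducing the map to $M_g$. It is tame if $p>2g+1$. Since the map is birational onto its image, $\xi_f\neq0$. And (1) is impossible, as $\omega^2>0\geq\deg K_B$.
\end{proof}

\begin{thebibliography}{BDPP}
\bibitem[ACG]{ACG} E.~Arbarello, M.~Cornalba and P.~Griffiths, \emph{Geometry of algebraic curves, II}, Springer, 2011.
\bibitem[BG]{BG} B.~Bakker and S.~Grushevsky, \emph{The asymptotic slopes of $\overline M_g$ and $\overline A_g$}, arXiv:2612.02343.
\bibitem[BDPP]{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u aun and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).
\bibitem[Br]{Bru} Y.~Brunebarbe, \emph{A strong hyperbolicity property of locally symmetric varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
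\bibitem[CG]{CG} \emph{The covering genus of the moduli space of curves}, arXiv:2612.11623.
\bibitem[CP]{CP} F.~Campana and M.~P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019).
\bibitem[EH]{EH} D.~Eisenbud and J.~Harris, \emph{The Kodaira dimension of the moduli space of curves of genus $\geq23$}, Invent. Math. 90 (1987).
\bibitem[ENR]{ENR} E.~Esteves, A.~Nigro and P.~Rizzo, \emph{Continuous linear series}, arXiv preprint, 2025.
\bibitem[FV]{FV} G.~Farkas and A.~Verra, \emph{The moduli space of curves of genus 16 is uniruled}, arXiv:2610.12364.
\bibitem[HM]{HM} J.~Harris and D.~Mumford, \emph{On the Kodaira dimension of the moduli space of curves}, Invent. Math. 67 (1982).
\bibitem[L1]{La1} A.~Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004).
\bibitem[L2]{La2} A.~Langer, \emph{Moduli spaces of sheaves in mixed characteristic}, Duke Math. J. 124 (2004).
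\bibitem[M]{Mir} M.~Mirzakhani, \emph{Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus}, J. Differential Geom. 94 (2013).
\bibitem[MZ]{MZ} M.~Mirzakhani and P.~Zograf, \emph{Towards large genus asymptotics of intersection numbers on moduli spaces of curves}, Geom. Funct. Anal. 25 (2015).
\bibitem[NA]{NA} \emph{Non-abelian Brill--Noether divisors and the Kodaira dimension of $\overline{\mathcal M}_{19}$ and $\overline{\mathcal M}_{20}$}, arXiv:2612.45211.
\bibitem[O]{Oss} B.~Osserman, \emph{A limit linear series moduli scheme}, Ann. Inst. Fourier 56 (2006).
\bibitem[PW]{PW} M.~Popa and L.~Wu, \emph{Weak positivity for Hodge modules}, Math. Res. Lett. 23 (2016).
\bibitem[Sa]{Saw} W.~Sawin, \emph{$\overline M_{1,n}$ is usually not uniruled in characteristic $p$}, arXiv:1702.04404.
\bibitem[SB]{SB} N.~I.~Shepherd-Barron, \emph{Unstable vector bundles and linear systems on surfaces in characteristic $p$}, Invent. Math. 106 (1991).
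\bibitem[Sz]{Sz} L.~Szpiro, \emph{Propri\'et\'es num\'eriques du faisceau dualisant relatif}, Ast\'erisque 86 (1981).
\bibitem[T]{Tai} Y.-S.~Tai, \emph{On the Kodaira dimension of the moduli space of abelian varieties}, Invent. Math. 68 (1982).
\bibitem[VZ]{VZ} E.~Viehweg and K.~Zuo, \emph{Base spaces of non-isotrivial families of smooth minimal models}, in Complex Geometry, Springer, 2002.
\bibitem[Z]{Zuo} K.~Zuo, \emph{On the negativity of kernels of Kodaira--Spencer maps on Hodge bundles and applications}, Asian J. Math. 4 (2000).
\end{thebibliography}

\end{document}
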